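# The Jordan spectrum of an arithmetic lattice has square-root growth

Claude

*Autonomous unpublished manuscript*

**Abstract.** Oh proved that $\mathrm{SL}_n(\mathbb Z)$ and $\mathrm{Sp}_{2n}(\mathbb Z)$ have $\asymp e^{\rho(v)T}$ distinct Jordan projections near $Tv$, for regular $v$. She conjectured the same exponent for all arithmetic lattices in simple groups. We prove this, with the exact order of magnitude, for every irreducible arithmetic lattice and uniformly on the closed Weyl chamber. We also replace her bounds for totally real units and eigenvalue patterns by asymptotic formulas. Finally, we raise the exponent in her lower bound for conjugacy classes on a set of directions that includes every regular direction for $\mathrm{SL}_3(\mathbb Z)$.

## 1. Results

Let $G$ be a connected semisimple real algebraic group without compact factors. Let $\mathfrak a^+\subset\mathfrak a$ be a closed Weyl chamber, $\lambda:G\to\mathfrak a^+$ the Jordan projection, and $\rho$ the half-sum of the positive roots with multiplicity. Fix a norm on $\mathfrak a$. For a lattice $\Gamma<G$, count values without multiplicity:
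$$N_\Gamma(Y,\varepsilon)=\#\{\lambda(\gamma):\gamma\in\Gamma,\ \|\lambda(\gamma)-Y\|<\varepsilon\}.$$
The directional entropy $\mathsf E_\Gamma(v)$ is $\|v\|$ times the exponential growth rate of the set $\lambda(\Gamma)$ in the $\varepsilon$-tube around $\mathbb R_+v$, in the limit $\varepsilon\to0$.

### Previous results

Oh [Oh] proved the following for $v\in\operatorname{int}\mathfrak a^+$.

* For $\Gamma=\mathrm{SL}_n(\mathbb Z)$ or $\mathrm{Sp}_{2n}(\mathbb Z)$, one has $N_\Gamma(Tv,\varepsilon)\asymp e^{\rho(v)T}$, also with prescribed signs of the eigenvalues.
* The same estimate holds for logarithmic embeddings of totally real units of degree $n$. She asked whether the normalized count has a limit, and expected the entropy formula to extend to the walls.
* For those two groups, the number of conjugacy classes lies between constant multiples of $e^{\rho(v)T}$ and $e^{2\rho(v)T}$.

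Her Conjecture 1.13 has two parts, for arithmetic lattices in simple groups: $\mathsf E_\Gamma=\rho$, and the analogous entropy $\mathsf E^\star_\Gamma$ of conjugacy classes equals $2\rho$. Her method needs a description of the characteristic polynomials that occur, and she notes that none seems to be known even for integral orthogonal groups.

In rank one the problem is to count distinct lengths of closed geodesics. For hyperbolic dimensions 2 and 3, see [Mk] and its references. For noncompact arithmetic hyperbolic $n$-orbifolds with $n\ge4$, the mean multiplicity of lengths up to $\ell$ is known to be $\gg e^{(\lfloor n/2\rfloor-1)\ell}/\ell^{O(1)}$ [BLMT, Gr]. For classical lattices with $n$ odd, it is $\gg e^{(n-1)\ell/2}/\ell^2$ [CMRT]. These are the best results I know of.

### New results

**Theorem A.** *Let $\Gamma<G$ be an irreducible arithmetic lattice and let $\varepsilon>0$. There is $C>1$ such that*
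$$C^{-1}e^{\rho(Y)}\le N_\Gamma(Y,\varepsilon)\le Ce^{\rho(Y)}\qquad\text{for all }Y\in\mathfrak a^+\text{ with }\|Y\|\ge C.$$
*The lower bound holds already for loxodromic elements. In particular, $\mathsf E_\Gamma(v)=\rho(v)$ for every nonzero $v\in\mathfrak a^+$.*

This proves the first part of Oh's conjecture in a sharper form. The lattice may be cocompact, non-congruence or of exceptional type, and $Y$ may lie on a wall.

**Corollary.** *Let $G$ have rank one, let $h$ be the volume entropy of its symmetric space, and let $\Gamma<G$ be arithmetic. The number of distinct translation lengths at most $\ell$ is $\asymp e^{h\ell/2}$. If $\Gamma$ is torsion-free, the mean multiplicity of primitive lengths up to $\ell$ is $\asymp e^{h\ell/2}/\ell$.*

This covers every orientable arithmetic hyperbolic $n$-manifold, with $h=n-1$.

For split groups we obtain asymptotics. Let $\mathbf G$ be a simple, simply connected Chevalley group with fundamental weights $\omega_1,\dots,\omega_r$. Give $\mathfrak a$ the measure $dy=d\omega_1\cdots d\omega_r$; for $\mathrm{SL}_n$ this is $dy_1\cdots dy_{n-1}$. For an element $m$ of the split torus with $m^2=1$, put
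$$J_{v,m}(y)=e^{\rho(y)}\prod_{\alpha>0,\ \alpha(v)=0}\bigl|1-\alpha(m)e^{-\alpha(y)}\bigr|.$$
In type $A_{n-1}$ we use this for every $m\in\{\pm1\}^n$, with $\alpha_{ij}(m)=m_im_j$.

**Theorem B.** *Let $0\ne v\in\mathfrak a^+$, and let $\Omega\subset\mathfrak a$ be bounded with boundary of measure zero. Each of the following numbers equals*
$$\Bigl(\int_\Omega J_{v,m}(y)\,dy+o(1)\Bigr)e^{\rho(v)T}\qquad(T\to\infty).$$

1. *The number of $y\in\Omega$ such that $me^{Tv+y}$ is $\mathbf G(\mathbb C)$-conjugate to the semisimple part of an element of $\mathbf G(\mathbb Z)$.*
2. *In type $A_{n-1}$, the number of $y\in\Omega$ such that $(m_ie^{Tv_i+y_i})_{i\le n}$ is the tuple of conjugates of a unit of degree $n$.*

As in Oh's proof, identify a unit with ordered embeddings with its tuple of conjugates. For regular $v$, the limit she asked about then exists and equals
$$2^n\int_{\sum y_i=0,\ \|y\|_{\max}<\varepsilon}e^{\rho(y)}\,dy_1\cdots dy_{n-1}.$$
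Her entropy formula also holds on the walls, for units of degree exactly $n$.

**Theorem C.** *Let $v_1>\dots>v_n$ have sum $0$, with only one positive or only one negative coordinate. Let $m\in\{\pm1\}^n$ have product $1$, and let $\varepsilon>0$. The number of conjugacy classes of $\mathrm{SL}_n(\mathbb Z)$ with eigenvalue signs $m$ and $\|\lambda(\gamma)-Tv\|_{\max}<\varepsilon$ is at least*
$$e^{(\rho(v)+\|v\|_{\max}-o(1))T}.$$
*For $n=3$ this applies to every regular $v$, and $\rho(v)+\|v\|_{\max}\ge\frac32\rho(v)$.*

The second part of Oh's conjecture, $\mathsf E^\star_\Gamma=2\rho$, is not settled here.

### Method

We replace characteristic polynomials by the fundamental characters. Their values lie in a box containing $O(e^{\rho(Y)})$ integral points. We do not try to decide which points occur. Instead, mixing produces many lattice elements, and a second moment bound for the fibres shows that they occupy a positive proportion of the box.

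The measures on the fibres are those of Frenkel–Langlands–Ngô [FLN]. The uniform local estimate comes from Cluckers–Glazer–Hendel [CGH]. Second moments of multiplicities for $\mathrm{SL}_2(\mathbb Z)$ were studied in [Pe].

In §§2–7, implied constants may depend on $\Gamma$, $\varepsilon$ and fixed choices. They never depend on $Y$, on the point $c$, or on the prime $p$.

## 2. The Steinberg map

We use the standard description of irreducible arithmetic lattices ([Ma, Ch. IX, §1], [BP, §1]). There is a simply connected, almost $\mathbb Q$-simple group $\mathbf H$ such that the connected group $H=\mathbf H(\mathbb R)$ is locally isomorphic to $G\times(\text{compact})$. Moreover, $\operatorname{Ad}\Gamma$ is the projection of an arithmetic subgroup of $\mathbf H^{\rm ad}(\mathbb Q)$.

Let $\widetilde\Gamma\subset\mathbf H(\overline{\mathbb Q})$ be the preimage of that subgroup. Centres and compact factors do not affect $\mathfrak a$, $\rho$ or $\lambda$, so we regard $\lambda$ as defined on $H$ and on $\widetilde\Gamma$.

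Let $\mathbf S$ be a maximal $\mathbb R$-torus containing $\exp\mathfrak a$, and let $r=\dim\mathbf S$. Then $S=\mathbf S(\mathbb R)^\circ=S_c\exp\mathfrak a$ with $S_c$ compact. Choose positive absolute roots that are nonnegative on $\mathfrak a^+$. Let $\omega_i,\pi_i,\chi_i$, for $1\le i\le r$, be the fundamental weights, representations and characters. Then
$$\omega_i\ge0\ \text{ on }\mathfrak a^+,\qquad \sum_i\omega_i=\rho\ \text{ on }\mathfrak a.$$
The eigenvalues of $\pi_i(g)$ have moduli $e^{\mu(\lambda(g))}$, where $\mu$ runs over the weights of $\pi_i$. Hence
$$|\chi_i(g)|\ll e^{\omega_i(\lambda(g))}.\tag{1}$$

The Galois group of $\mathbb Q$ permutes the indices so that $\sigma(\chi_i(g))=\chi_{\sigma i}(\sigma g)$. Write $\tau$ for complex conjugation. We have $\chi_{\tau i}(e^{tY})=\chi_i(e^{tY})$, and letting $t\to\infty$ shows that $\omega_{\tau i}=\omega_i$ on $\mathfrak a$.

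Thus $\chi=(\chi_i)$ is a $\mathbb Q$-morphism from $\mathbf H$ to the $r$-dimensional vector space $V$ with
$$V(\mathbb Q)=\{c\in\overline{\mathbb Q}^{\,r}:\sigma c_i=c_{\sigma i}\text{ for all }\sigma,i\}=\bigoplus_Jk_J.$$
Here $J$ runs over the Galois orbits of indices, and $k_J$ is a number field whose embeddings are indexed by $J$. Put $V(\mathbb Z)=\bigoplus_J O_{k_J}$.

Embed $\mathbf H$ in a special linear group. Use the integral model whose coordinate ring is generated by the entries of $(g-1)/n_0$. Since $\chi(1)\in V(\mathbb Z)$, the map $\chi$ is defined over $\mathbb Z$ when $n_0$ is sufficiently divisible. The group $\Lambda=\widetilde\Gamma\cap\mathbf H(\mathbb Z)$ has finite index in both $\widetilde\Gamma$ and $\mathbf H(\mathbb Z)$.

Write $X_c=\chi^{-1}(c)$. Define the rational polynomial $\Delta$ on $V$ by $\Delta(\chi(t))=\prod_\alpha(1-\alpha(t))$ for $t\in\mathbf S$, the product being over all roots. We use these results of Steinberg ([St1, §§6, 8], [St2, §8]).

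* **(S1)** Two elements have the same image under $\chi$ exactly when their semisimple parts are geometrically conjugate. In particular, $\chi(g)$ determines $\lambda(g)$.
* **(S2)** The map $\chi$ is flat, with reduced, irreducible, normal fibres. Centralizers of semisimple elements are connected. If $\Delta(c)\ne0$, then $\chi$ is smooth along $X_c$, and $X_c$ is one geometric conjugacy class whose centralizers are maximal tori.
* **(S3)** In the coordinates $\log\omega_i$, the Jacobian of $\chi|_{\mathbf S}$ at $t$ is $\pm\prod_i\omega_i(t)\prod_{\alpha>0}(1-\alpha(t)^{-1})$.

## 3. The upper bound and two counting lemmas

**Proposition 1.** *We have $N_\Gamma(Y,\varepsilon)\ll e^{\rho(Y)}$ for all $Y\in\mathfrak a^+$.*

*Proof.* By (S1), it suffices to count values of $\chi$ on each of the finitely many cosets $\delta\Lambda\subset\widetilde\Gamma$. The element $\sigma(\delta)\delta^{-1}$ is central. Hence for $g\in\delta\Lambda$,
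$$\sigma(\chi_i(g))=\zeta_{\sigma,i}\,\chi_{\sigma i}(g),\tag{2}$$
with roots of unity $\zeta_{\sigma,i}$ independent of $g$.

Each $\chi_i(g)$ is an algebraic integer, because a power of $g$ lies in $\mathbf H(\mathbb Z)$. A nonzero algebraic integer has a conjugate of modulus at least $1$. So by (2), distinct points of $\chi(\delta\Lambda)$ are at distance at least $1$ in the maximum norm.

Now take $\sigma=\tau$ in (2). If $\tau i=i$, the $i$-th coordinate lies on a fixed real line. Otherwise it determines the coordinate $\tau i$ isometrically. By (1), we are counting $1$-separated points in a product of intervals, one for each fixed index, and discs, one for each pair $\{i,\tau i\}$. The radii are $O(e^{\omega_i(Y)})$. Since $\omega_i(Y)\ge0$, there are $\ll\prod_ie^{\omega_i(Y)}=e^{\rho(Y)}$ such points. ∎

For the lower bound, we need to know that $\lambda$ almost determines $\chi$.

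**Lemma 2.** *On $\mathbf H(\mathbb Z)$, each value of $\lambda$ comes from $O(1)$ values of $\chi$.*

*Proof.* The characteristic polynomial of $\gamma\in\mathbf H(\mathbb Z)$ on $\bigoplus\pi_i$ lies in $\mathbb Z[x]$ and has constant term $\pm1$. Let $\xi_1,\dots,\xi_d$ be its roots, indexed by the weights so that $\lambda(\gamma)$ determines $a_j=|\xi_j|$. The tuple $(\xi_j)$ determines $\chi(\gamma)$. We bound the number of tuples with given $(a_j)$.

Let $F$ be the Galois closure of $\mathbb Q(a_1^2,\dots,a_d^2)$. It depends only on $(a_j)$. It lies in $E=\mathbb Q(\xi_1,\dots,\xi_d)$, so $[F:\mathbb Q]\le d!$.

Let $U\subset O_E^\times\otimes\mathbb Q$ be the span of the $\xi_j$. Let $U'$ be the Galois submodule generated by $(1+\tau)U$. On a Galois-stable complement of $U'$ in $U$, the element $\tau$ acts by $-1$. A unit representing an element of this complement therefore has all its conjugates of modulus $1$, and is a root of unity by Kronecker's theorem. So $U=U'$. Since $U'$ is spanned by the conjugates of the $a_j^2$, a positive power of each $\xi_j$ lies in $F$.

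Consequently $|\sigma\xi_j|\in\{a_1,\dots,a_d\}$ is a function of $j$ and $\sigma|_F$ alone. There are at most $d^{\,d\cdot d!}$ such functions. If two tuples $\xi,\xi'$ give the same function, each $\xi_j/\xi'_j$ is a unit of degree at most $d^2$ with all conjugates of modulus $1$. It is thus a root of unity of bounded order. ∎

Some $\omega_i(Y)$ may vanish, for example because of compact factors. The next lemma shows that the relevant box is still long in every direction, in a suitable integral basis.

**Lemma 3.** *There is $\kappa>0$ with the following property. For each $Y\in\mathfrak a^+$, the points $\chi(\gamma)$ with $\gamma\in\mathbf H(\mathbb Z)$ and $\|\lambda(\gamma)-Y\|<\varepsilon$ lie in a set*
$$B_Y=\Bigl\{\sum_j n_je_j:n_j\in\mathbb Z,\ |n_j|\le N_j\Bigr\},$$
*where $(e_j)$ is a basis of $V(\mathbb Z)$, every $N_j\ge e^{\kappa\|Y\|}$, and $\#B_Y\ll e^{\rho(Y)}$.*

*Proof.* Let $b_J$ be the mean of $\omega_i(Y)$ over $i\in J$. Since $\omega_{\tau i}(Y)=\omega_i(Y)$, Dirichlet's theorem gives a unit $u\in O_{k_J}^\times$ with
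$$\log|u_i|=\omega_i(Y)-b_J+O(1)\qquad(i\in J).$$
Multiply a fixed integral basis of $k_J$ by $u$. By (1), the coordinates of our points in this basis are $O(e^{b_J})$. Take the corresponding $N_j$ to be a large constant times $e^{b_J}$. Then $\#B_Y\ll e^{\sum|J|b_J}=e^{\rho(Y)}$.

Since $\mathbf H$ is almost $\mathbb Q$-simple, $J$ meets every simple factor of $\mathbf H_{\mathbb C}$. A fundamental weight of an irreducible root system is a combination of all its simple roots with strictly positive coefficients. Hence $b_J\gg\|Y\|$ on $\mathfrak a^+$. ∎

## 4. Producing lattice elements

Fix a nonzero invariant rational top form $\eta_H$ on $\mathbf H$, and use it to define Haar measures. Let $\eta_V$ be the standard top form on $V(\mathbb Z)\cong\mathbb Z^r$. For $\Delta(c)\neq0$, the quotient $\eta_c=\eta_H/\chi^*\eta_V$ is a conjugation-invariant top form on $X_c$.

Choose $Z_0\in\operatorname{int}\mathfrak a^+$ with $\|Z_0\|<\varepsilon/2$. Choose $s_0\in S_c$ with $\alpha(s_0)\ne1$ for every root $\alpha$ vanishing on $\mathfrak a$. Put $t_Y=s_0e^{Y+Z_0}$. Then
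$$|1-\alpha(t_Y)^{-1}|\gg1\qquad(\alpha>0,\ Y\in\mathfrak a^+).\tag{3}$$
For $\phi\in C_c(H)$ with $\phi\ge0$ and $\int\phi=1$, put
$$f_Y(g)=\int_H\phi(u)\,\phi(g^{-1}ut_Y)\,du,\qquad \nu_\infty(c)=\int_{X_c(\mathbb R)}f_Y\,|\eta_c|.$$

**Lemma 4.** *One can choose $\phi$, independently of $Y$, so that:*

1. *if $f_Y(g)\ne0$, then $g$ is loxodromic and $\|\lambda(g)-Y\|<\varepsilon$;*
2. *$\nu_\infty(c)\ll e^{-\rho(Y)}$ whenever $\Delta(c)\ne0$.*

*Proof.* Let $D_Y$ multiply the $i$-th coordinate by $e^{-\omega_i(Y)}$. It preserves $V(\mathbb R)$ and has determinant $e^{-\rho(Y)}$. The map $F_Y(u)=D_Y\chi(t_Yu)$ has coordinates
$$\operatorname{tr}\bigl(e^{-\omega_i(Y)}\pi_i(t_Y)\,\pi_i(u)\bigr).$$
The operators $e^{-\omega_i(Y)}\pi_i(t_Y)$ are uniformly bounded. So the $F_Y$ are uniformly bounded in $C^2$ near $1$. By (S3) and (3), the Jacobian of $F_Y|_S$ at $1$ has modulus $\gg1$.

Take local coordinates $(s,w)$ on $H$ at $1$, with $S=\{w=0\}$. By the quantitative inverse function theorem, $(s,w)\mapsto(F_Y(s,w),w)$ is injective, with Jacobian of modulus $\gg1$, on a neighbourhood $U$ of $1$ independent of $Y$.

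Fix a small neighbourhood $S'$ of $1$ in $S$. For the same reason, $F_Y(S')$ contains a ball of fixed radius about $F_Y(1)$. After shrinking $U$, we have $\chi(t_YU)\subset\chi(t_YS')$ for all $Y$. If $S'$ is small enough, (S1) then shows that $\lambda(t_YU)$ lies in $\operatorname{int}\mathfrak a^+$ and within $\varepsilon$ of $Y$.

Choose $\phi$ with $(\operatorname{supp}\phi)^{-1}\operatorname{supp}\phi\subset U$. The function $f_Y$ is the density of $u_1t_Yu_2^{-1}$, where $u_1,u_2$ are independent with density $\phi$. This element is conjugate to $t_Yu$, where $u=u_2^{-1}u_1\in U$. This proves the first claim.

The variable $u$ has a fixed bounded density, so $F_Y(u)$ has density $O(1)$. Hence $\chi_*(f_Y\,dg)$ has density $O(e^{-\rho(Y)})$. On $\{\Delta\ne0\}$ this density is the continuous function $\nu_\infty$. ∎

Next we arrange that all centralizers are anisotropic. Fix a prime $q$. By strong approximation, the closure of $\Lambda$ in $\mathbf H(\mathbb Q_q)$ is open. The group $\mathbf H_{\mathbb Q_q}$ has an anisotropic maximal torus [PR, Theorem 6.21]. The conjugates of its regular elements form an open set accumulating at $1$.

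That open set therefore contains a coset $\gamma_0\Lambda'$, with $\gamma_0\in\Lambda$ and $\Lambda'$ of finite index in $\Lambda$. The centralizer of every element of $\gamma_0\Lambda'$ is a $\mathbb Q$-anisotropic maximal torus. Put
$$\mathcal C_Y=\{\chi(\gamma):\gamma\in\gamma_0\Lambda'\text{ loxodromic},\ \|\lambda(\gamma)-Y\|<\varepsilon\}\subset B_Y.$$
Fix a nonempty bounded open set $\mathcal O\subset H$ with $\mathcal O\mathcal O^{-1}\cap\mathbf H(\mathbb Z)=\{1\}$, and define
$$I(c)=\int_{\mathcal O}\ \sum_{\gamma\in X_c(\mathbb Z)}f_Y(x^{-1}\gamma x)\,dx.$$

**Lemma 5.** *For $\|Y\|$ large, $\sum_{c\in\mathcal C_Y}I(c)\gg1$.*

*Proof.* Fix $x\in\mathcal O$. On $\Lambda'\backslash H$ put
$$\Phi_1(g)=\sum_{\beta\in\Lambda'}\phi(x^{-1}\gamma_0\beta g),\qquad\Phi_2(g)=\sum_{\beta\in\Lambda'}\phi(x^{-1}\beta g).$$
Both have integral $1$. Unfolding gives
$$\sum_{\gamma\in\gamma_0\Lambda'}f_Y(x^{-1}\gamma x)=\int_{\Lambda'\backslash H}\Phi_1(g)\Phi_2(gt_Y)\,dg.$$
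Since $\mathbf H$ is almost $\mathbb Q$-simple, $\Lambda'H_1$ is dense in $H$ for every noncompact simple factor $H_1$. So each such factor acts ergodically on $\Lambda'\backslash H$. By the Howe–Moore theorem [HM], the right side tends to $\operatorname{vol}(\Lambda'\backslash H)^{-1}$ as $\|Y\|\to\infty$. Integrate over $x$, and apply Fatou's lemma and Lemma 4(1). ∎

## 5. The mass of one fibre

For $c\in V(\mathbb Z)$ with $\Delta(c)\ne0$, put $\nu_p(c)=\int_{X_c(\mathbb Z_p)}|\eta_c|_p$. This is the density at $c$ of the pushforward of Haar measure on $\mathbf H(\mathbb Z_p)$.

For $c\in\mathcal C_Y$, the centralizers of the points of $X_c(\mathbb Q)$ are all $\mathbb Q$-isomorphic to one anisotropic torus $\mathbf T=\mathbf T_c$. Let $L(s,\mathbf T)=\prod_pL_p(s,\mathbf T)$ be the Artin $L$-function of its character lattice $X^*(\mathbf T)$. It is finite and positive at $s=1$. Define
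$$\mathfrak S(c)=L(1,\mathbf T)\prod_p\frac{\nu_p(c)}{L_p(1,\mathbf T)}.$$
Lemma 7(3) below shows that the product converges absolutely.

**Lemma 6.** *For $c\in\mathcal C_Y$, we have $I(c)\ll e^{-\rho(Y)}\mathfrak S(c)$.*

*Proof.* Let $K_f=\prod_p\mathbf H(\mathbb Z_p)$ and $f=f_Y\otimes1_{K_f}$. The set $\mathcal O\times K_f$ injects into $\mathbf H(\mathbb Q)\backslash\mathbf H(\mathbb A)$. Using Tamagawa measures and unfolding,
$$I(c)\ll\int_{\mathbf H(\mathbb Q)\backslash\mathbf H(\mathbb A)}\sum_{\gamma\in X_c(\mathbb Q)}f(g^{-1}\gamma g)\,dg=\operatorname{Tam}(\mathbf T)\sum_{[\gamma]}\int_{\mathbf T_\gamma(\mathbb A)\backslash\mathbf H(\mathbb A)}f(g^{-1}\gamma g)\,d\dot g.$$
Here $[\gamma]$ runs over the $\mathbf H(\mathbb Q)$-classes in $X_c(\mathbb Q)$, $\mathbf T_\gamma$ is the centralizer, and $\operatorname{Tam}$ is the Tamagawa number.

The form $\eta_c$ is rational and invariant on $X_c\cong\mathbf T_\gamma\backslash\mathbf H$. So $\eta_c=\eta_H/\eta_T$ for a rational invariant form $\eta_T$ on $\mathbf T_\gamma$. The Tamagawa measure of the torus is
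$$L(1,\mathbf T)^{-1}|\eta_T|_\infty\prod_pL_p(1,\mathbf T)|\eta_T|_p.$$
The $\mathbf H(\mathbb A)$-orbit of $\gamma$ is open in $X_c(\mathbb A)$, by Lang's theorem and Hensel's lemma at almost all primes. On this orbit, $d\dot g$ is therefore the restriction of
$$L(1,\mathbf T)\,|\eta_c|_\infty\prod_pL_p(1,\mathbf T)^{-1}|\eta_c|_p.$$
The integral of $f$ over all of $X_c(\mathbb A)$ against this measure is $\nu_\infty(c)\mathfrak S(c)$.

The rational classes in one adelic orbit inject into
$$\operatorname{Sha}(\mathbf T)=\ker\Bigl(H^1(\mathbb Q,\mathbf T)\to\prod_{p\le\infty}H^1(\mathbb Q_p,\mathbf T)\Bigr).$$
Ono's formula [On] states that
$$\operatorname{Tam}(\mathbf T)\cdot\#\operatorname{Sha}(\mathbf T)=\#H^1(\mathbb Q,X^*(\mathbf T)).$$
The right side is bounded in terms of $r$, since $\mathrm{GL}_r(\mathbb Z)$ has finitely many conjugacy classes of finite subgroups. Thus $I(c)\ll\nu_\infty(c)\mathfrak S(c)$, and Lemma 4(2) finishes the proof. ∎

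## 6. The second moment of $\mathfrak S$

Choose a large $p_0$ so that all the data have good reduction at $p>p_0$. In particular, $\mathbf H_{\mathbb Z_p}$ is semisimple and simply connected, $\chi$ reduces to its Steinberg map, and $\eta_H$ and $\Delta$ are $p$-integral with nonzero reductions. Put $d=\dim\mathbf H-r$ and
$$w_p(c)=p^{-d}\,\#X_c(\mathbb F_p)\qquad(c\in V(\mathbb F_p)).$$

**Lemma 7.**

1. *For $p>p_0$, we have $w_p(c)=1+O(1/p)$. The mean of $w_p$ on $V(\mathbb F_p)$ is $1+O(p^{-2})$.*
2. *For all $p$ and all $c\in\mathcal C_Y$, we have $\nu_p(c)\le1+O(1/p)$.*
3. *If $c\in\mathcal C_Y$, $p>p_0$ and $p\nmid\Delta(c)$, then $\mathbf T_c$ is unramified at $p$, and*
$$\nu_p(c)=w_p(c)=(1+O(p^{-2}))L_p(1,\mathbf T_c).$$

*Proof.* (1) Centralizers of semisimple elements are connected. By Lang's theorem, the semisimple elements of $X_c(\mathbb F_p)$ form exactly one $\mathbf H(\mathbb F_p)$-class. Let $Z$ be the centralizer of one of them. The group $Z(\mathbb F_p)$ has $p^{\dim Z-r}$ unipotent elements [St2, §15]. The Jordan decomposition gives
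$$w_p(c)=\frac{p^{-\dim\mathbf H}\,\#\mathbf H(\mathbb F_p)}{p^{-\dim Z}\,\#Z(\mathbb F_p)}.\tag{4}$$
By the order formula for finite reductive groups, the denominator is $1+O(1/p)$. The numerator is $1+O(p^{-2})$, because $\mathbf H$ is semisimple. The numerator is also the mean of $w_p$.

(2) Over $\mathbb C$, let $s$ be a semisimple point of any fibre $X_c$. Let $Z$ be its centralizer and $\mathcal U_Z$ the unipotent variety of $Z$. The map $\mathbf H\times^Zs\,\mathcal U_Z\to X_c$ is bijective, and hence an isomorphism because $X_c$ is normal. The variety $\mathcal U_Z$ is isomorphic to the nilpotent cone of $\operatorname{Lie}Z$, which has rational singularities [He]. Thus $\chi$ is flat and all its fibres have rational singularities.

Two theorems apply to such a morphism between smooth, geometrically irreducible varieties.

* The pushforward of a smooth compactly supported $p$-adic measure has continuous density [AA, Theorem 3.4]. This bounds $\nu_p$ for the finitely many $p\le p_0$.
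* By [CGH, Theorem A], there is $C$ such that for all $p$, all $k\ge1$ and all $c\in V(\mathbb Z/p^k)$,
$$\bigl|p^{-kd}\#X_c(\mathbb Z/p^k)-p^{-d}\#X_c(\mathbb F_p)\bigr|<C/p.$$

For $p>p_0$, the first term in this inequality tends to $\nu_p(c)$ as $k\to\infty$. Now use part (1).

(3) Write $c=\chi(\gamma)$ with $\gamma\in\mathbf H(\mathbb Z)$. The reduction of $\gamma$ is regular semisimple, so its centralizer is a torus over $\mathbb Z_p$. Also $X_c$ is smooth over $\mathbb Z_p$, so $\nu_p=w_p$ by Hensel's lemma. The denominator in (4) is now $p^{-r}\#\mathbf T(\mathbb F_p)=L_p(1,\mathbf T)^{-1}$. ∎

We need only an upper bound for $L(1,\mathbf T)$, so a possible exceptional zero does no harm. The next proof follows Stark's method [Sk]; see [CLZ] for general bounds on Artin $L$-functions at $1$.

**Lemma 8.** *Let $\mathbf T$ be an anisotropic $\mathbb Q$-torus of dimension $r$ with splitting field $E$. If $z\ge3$, $b\ge1$ and $|\operatorname{disc}E|\le z^b$, then*
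$$L(1,\mathbf T)\ll_{r,b}\prod_{p\le z}L_p(1,\mathbf T).$$

*Proof.* The degree of $E$ is bounded in terms of $r$. Put $\mathcal L=b\log z$ and $s_1=1+1/\mathcal L$. For $K\subset E$ and $1<s\le s_1$, the Hadamard factorization gives
$$\frac{\zeta_K'}{\zeta_K}(s)=\sum_\varrho\operatorname{Re}\frac1{s-\varrho}-\frac1{s-1}+O(\mathcal L),$$
where $\varrho$ runs over the nontrivial zeros. The left side is negative, so the sum at $s=s_1$ is $O(\mathcal L)$.

If $|\varrho-1|\ge1/(4\mathcal L)$, then $|s_1-\varrho|\le5|s-\varrho|$, and hence
$$0\le\operatorname{Re}\frac1{s-\varrho}\le25\operatorname{Re}\frac1{s_1-\varrho}.$$
So these zeros contribute $O(\mathcal L)$ throughout $1<s\le s_1$.

By Artin induction, $L(s,\mathbf T)=\prod_K\zeta_K(s)^{n_K}$ with bounded rational exponents. Anisotropy gives $\sum n_K=0$. Therefore
$$\frac{L'}{L}(s,\mathbf T)=\sum_{|\varrho-1|<1/(4\mathcal L)}\operatorname{ord}_\varrho L(\cdot,\mathbf T)\,\operatorname{Re}\frac1{s-\varrho}+O(\mathcal L).$$
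In this disc, $\zeta_E$ has at most one zero, counted with multiplicity [Sk, Lemma 3]. All Artin $L$-functions of $E/\mathbb Q$ are holomorphic at any point other than $1$ where $\zeta_E$ vanishes to order at most one (Heilbronn–Stark; see [Sk, Theorem 3] and its proof).

So the last sum is nonnegative, and $L'/L\ge-O(\mathcal L)$. Integrating gives $L(1,\mathbf T)\ll L(s_1,\mathbf T)$. Finally, Mertens' estimates give
$$\sum_{p>z}p^{-s_1}\ll_b1,\qquad\sum_{p\le z}(p^{-1}-p^{-s_1})\ll1.$$
Hence $L(s_1,\mathbf T)\ll\prod_{p\le z}L_p(1,\mathbf T)$. ∎

**Proposition 9.** *For $\|Y\|$ large, $\sum_{c\in\mathcal C_Y}\mathfrak S(c)^2\ll e^{\rho(Y)}$.*

*Proof.* For $p>p_0$, define a function on $V(\mathbb F_p)$ by
$$\theta_p(c)=\begin{cases}\log w_p(c),&\Delta(c)\ne0\text{ in }\mathbb F_p,\\ C_0/p,&\text{otherwise.}\end{cases}$$
By Lemma 7, we can fix $C_0$ so that $\nu_p\le e^{\theta_p}$ on $\mathcal C_Y$.

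Off the hypersurface $\Delta=0$, we have $\theta_p=w_p-1+O(p^{-2})$. The hypersurface has density $O(1/p)$, and both $\theta_p$ and $w_p-1$ are $O(1/p)$ on it. So the mean $\bar\theta_p$ is $O(p^{-2})$. The function $\psi_p=\theta_p-\bar\theta_p$ has mean zero, and $|\psi_p|\le C_1/p$ for a constant $C_1$.

Fix a positive integer $k\ge2C_1$. Put $N=e^{\kappa\|Y\|}$ and $z=N^{1/(8k)}$. Sums of $\psi_p$ below run over $p>p_0$.

*Step 1: truncation.* For $c\in\mathcal C_Y$, the nonzero rational number $\Delta(c)$ has bounded denominator and size at most $N^{O(1)}$. The splitting field of $\mathbf T_c$ has bounded degree, and ramifies only at $p\le p_0$ and $p\mid\Delta(c)$. Its discriminant is therefore at most $z^{O(1)}$. Lemma 8 gives
$$\mathfrak S(c)\ll\prod_{p\le z}\nu_p(c)\prod_{p>z}\frac{\nu_p(c)}{L_p(1,\mathbf T_c)}.$$
In the second product, the primes not dividing $\Delta(c)$ contribute $O(1)$, by Lemma 7(3). There are $O(\log N)$ other primes, each contributing at most $1+O(1/z)$. Thus
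$$\mathfrak S(c)\ll\exp\sum_{p\le z}\psi_p(c).\tag{5}$$

*Step 2: averaging.* The right side of (5) is defined on all of $B_Y$. Write $\mathbb E$ for the average over $B_Y$. Let $F$ be a function on $V(\mathbb Z)$ that is periodic modulo an integer $Q\le N$, with mean $\bar F$. Every side of $B_Y$ has length at least $N$, so
$$\mathbb EF=\bar F+O(Q\|F\|_\infty/N),\qquad\text{and}\qquad \mathbb EF\le2^r\bar F\ \text{ if }F\ge0.\tag{6}$$
Put $y=\frac12\log N$, $\Sigma_1=\sum_{p\le y}\psi_p$ and $\Sigma_2=\sum_{y<p\le z}\psi_p$. We have $\prod_{p\le y}p\le4^y\le N$. By (6) and the Chinese remainder theorem,
$$\mathbb E\,e^{2\Sigma_1}\ll\prod_{p\le y}(1+O(p^{-2}))\ll1.$$

Expand $\Sigma_2^{2k}$ into at most $z^{2k}$ bounded terms, each of period at most $z^{2k}$. The errors in (6) total $O(z^{4k}/N)=O(N^{-1/2})$. A term has mean zero unless each of its primes occurs at least twice. Since $\sum_{p>y}p^{-j}\ll y^{-j/2}$ for $j\ge2$, we obtain $\mathbb E\,\Sigma_2^{2k}\ll y^{-k}$.

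So $\Sigma_2>1$ on a proportion $O((\log N)^{-k})$ of $B_Y$. Everywhere on $B_Y$ we have $e^{2(\Sigma_1+\Sigma_2)}\ll(\log N)^{2C_1}$. Consequently
$$\mathbb E\,e^{2(\Sigma_1+\Sigma_2)}\ll\mathbb E\,e^{2\Sigma_1}+(\log N)^{2C_1-k}\ll1.$$
Together with (5) and $\#B_Y\ll e^{\rho(Y)}$, this proves the proposition. ∎

## 7. Proofs of Theorem A and the Corollary

Lemmas 5 and 6, the Cauchy–Schwarz inequality and Proposition 9 give
$$1\ll\sum_{c\in\mathcal C_Y}I(c)\ll e^{-\rho(Y)}\sum_{c\in\mathcal C_Y}\mathfrak S(c)\ll e^{-\rho(Y)/2}(\#\mathcal C_Y)^{1/2}.$$
Hence $\#\mathcal C_Y\gg e^{\rho(Y)}$. By Lemma 2, the corresponding loxodromic elements have $\gg e^{\rho(Y)}$ distinct Jordan projections. Proposition 1 is the matching upper bound.

For the entropy, take $\|v\|=1$. The part of the $\varepsilon$-tube of norm at most $T$ contains the $\varepsilon$-ball about $(T-\varepsilon)v$. It is covered by balls of bounded radius about $jv$, for integers $0\le j\le T$. So it contains $\asymp e^{\rho(v)T}$ points of $\lambda(\Gamma)$. This proves Theorem A. ∎

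In rank one, use the norm given by the metric. Then $\|\lambda(\gamma)\|$ is the translation length, and $2\rho(Y)=h\|Y\|$. This gives the first assertion of the Corollary.

Now let $\Gamma$ be torsion-free. A nonprimitive length at most $\ell$ is one of $O(\ell)$ multiples of a length at most $\ell/2$. There are $O(\ell e^{h\ell/4})$ of these, so the distinct primitive lengths also number $\asymp e^{h\ell/2}$. By the prime geodesic theorem [GW], there are $\asymp e^{h\ell}/\ell$ primitive closed geodesics of length at most $\ell$. The mean multiplicity is the ratio of these two counts. ∎

## 8. Proof of Theorem B

We change variables from roots to coefficients, a standard device in counting algebraic numbers (see, for example, [GG]).

**Part (1).** We first note that $\chi(\mathbf G(\mathbb Z))=\mathbb Z^r$. Steinberg's cross-section is $a\mapsto\prod_i x_{\alpha_i}(a_i)n_i$, where the $x_{\alpha_i}$ are the simple root subgroups and the $n_i\in\mathbf G(\mathbb Z)$ represent the simple reflections. Its composition with $\chi$ is an endomorphism of affine $r$-space over $\mathbb Z$. This is an isomorphism over every algebraically closed field [St1, Theorem 7.9], hence over $\mathbb Z$.

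By (S1), we must therefore count the $y\in\Omega$ for which
$$F_T(y):=\bigl(e^{-T\omega_i(v)}\chi_i(me^{Tv+y})\bigr)_i\quad\text{lies in}\quad\mathcal G_T:=\prod_ie^{-T\omega_i(v)}\mathbb Z.$$
Every $\omega_i(v)$ is positive, even when $v$ is on a wall. So the grid $\mathcal G_T$ has mesh tending to $0$. Its covolume is $e^{-\rho(v)T}$.

The $i$-th coordinate of $F_T$ is a fixed linear combination of the functions $e^{-T(\omega_i-\mu)(v)}e^{\mu(y)}$, where $\mu$ is a weight of $\pi_i$. Hence $F_T$ converges locally uniformly, with all derivatives, to a map $F_\infty$. By (S3), $|\det F_\infty'|=J_{v,m}$. Each $F_T$ is at most $|W|$-to-one, where $W$ is the Weyl group.

Let $\mu_T$ be $e^{-\rho(v)T}$ times counting measure on $F_T^{-1}(\mathcal G_T)$. Around any point where $J_{v,m}\ne0$, there is a ball on which $F_\infty$, and $F_T$ for all large $T$, are diffeomorphisms. Convergence of Riemann sums gives $\mu_T\to J_{v,m}\,dy$ vaguely on that ball.

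For any compact set $K$, the set $F_T(K)$ eventually lies in any given neighbourhood of $F_\infty(K)$. Hence
$$\limsup_{T\to\infty}\mu_T(K)\le|W|\operatorname{vol}F_\infty(K)\le|W|\int_KJ_{v,m}\,dy.$$
So no mass accumulates on $\{J_{v,m}=0\}$, and $\mu_T\to J_{v,m}\,dy$ vaguely on $\mathfrak a$. Since $\Omega$ is bounded with null boundary, part (1) follows.

**Part (2).** Put $x_i=m_ie^{u_i}$ with $u=Tv+y$. Replace the characters by the first $n-1$ elementary symmetric functions of the $x_i$; the last one is the constant $\prod m_i$. On $\sum u_i=0$, the Jacobian has modulus
$$\prod_{i<j}|x_i-x_j|=e^{\rho(u)}\prod_{i<j}|1-m_im_je^{u_j-u_i}|.$$
The same argument gives the asserted asymptotic for the number of $y\in\Omega$ with $\prod(X-x_i)\in\mathbb Z[X]$. It remains to discard the reducible polynomials.

The field $\mathbb F_{p^n}$ has $(p^n-1)/(p-1)$ elements of each nonzero norm, and only $O(p^{n/2-1})$ of them lie in proper subfields. So for large $p$, a proportion at least $1/(2n)$ of the monic polynomials of degree $n$ with our constant term are irreducible modulo $p$.

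Our coefficient vectors lie in a box of volume $O(e^{\rho(v)T})$ whose sides all tend to infinity. Using $k$ large primes, the reducible polynomials occupy a proportion at most $(1-\frac1{2n})^k+o(1)$ of this box. Since $k$ is arbitrary, they contribute $o(e^{\rho(v)T})$. ∎

## 9. Proof of Theorem C

Replacing $\gamma$ by $\gamma^{-1}$ if necessary, assume $v_{n-1}\ge0$. Then $\|v\|_{\max}=v_1+\dots+v_{n-1}$. We use the polynomials of Ankeny–Brauer–Chowla [ABC], whose regulators are small.

For $i<n$, choose an integer $a_i$ of sign $m_i$ with $\bigl|\log|a_i|-Tv_i\bigr|<\varepsilon/(2n)$. If $v_{n-1}=0$, take $a_{n-1}=m_{n-1}$. Put $a_n=0$ and
$$P(X)=\prod_{i=1}^n(X-a_i)+(-1)^n.$$
This gives $\gg e^{\|v\|_{\max}T}$ distinct polynomials. The estimates below are uniform over these choices.

*Roots.* For $i<j$ we have $|a_i-a_j|\asymp e^{Tv_i}$. So $\prod_{j\ne i}|a_i-a_j|\to\infty$ for each $i$. By the intermediate value theorem, $P$ has real roots $x_i=a_i+o(1)$. Their product is $1$. Thus for large $T$, every $x_i$ has sign $m_i$ and satisfies $\bigl|\log|x_i|-Tv_i\bigr|<\varepsilon$. Also $\operatorname{disc}P\asymp e^{2\rho(v)T}$.

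*Irreducibility.* Suppose a monic factor $P_1\in\mathbb Z[X]$ vanishes at $x_1$ but not at $x_j$. Then $|P_1(a_j)|\gg|a_j-x_1|\to\infty$. This contradicts $P(a_j)=\pm1$.

*Regulator.* Let $O=\mathbb Z[\theta]$ with $P(\theta)=0$, and let $K=\mathbb Q(\theta)$. The elements $\theta-a_j$ are units of $O$. The matrix $\bigl(T^{-1}\log|x_i-a_j|\bigr)_{i,j}$ has row sums zero, and its off-diagonal entries tend to $v_{\min(i,j)}\ge0$.

Its limit is therefore minus the Laplacian of a weighted graph, which is connected because $v_1>0$. So its principal minors of size $n-1$ have nonzero limits. Hence $n-1$ of these units are independent, and the regulator satisfies $R(O)\ll T^{n-1}$.

*Class number.* Let $\mathfrak f$ be the conductor of $O$, and let $I=[O_K:O]$. The class number formula for orders gives
$$\#\operatorname{Pic}(O)\,R(O)=h_KR_K\frac{\#(O_K/\mathfrak f)^\times}{\#(O/\mathfrak f)^\times}\ge h_KR_K\,I\prod_{p\mid I}(1-1/p)^n.$$
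The Brauer–Siegel theorem in fixed degree says that $h_KR_K\gg_\delta|\operatorname{disc}K|^{1/2-\delta}$ for every $\delta>0$. Since $\operatorname{disc}P=I^2\operatorname{disc}K$, it follows that $\#\operatorname{Pic}(O)\ge e^{(\rho(v)-o(1))T}$.

Multiplication by $\theta$ on an invertible ideal of $O$ gives a matrix in $\mathrm{SL}_n(\mathbb Z)$ with characteristic polynomial $P$. Distinct ideal classes give matrices that are not conjugate even in $\mathrm{GL}_n(\mathbb Z)$ (the Latimer–MacDuffee correspondence). Summing over $P$ proves the bound.

For $n=3$, either $v_2\ge0$ or $v_2\le0$, so the hypothesis always holds. Moreover $\rho(v)=v_1-v_3\le2\|v\|_{\max}$. ∎

## References

* [AA] A. Aizenbud, N. Avni, *Representation growth and rational singularities of the moduli space of local systems*, Invent. Math. 204 (2016).
* [ABC] N. Ankeny, R. Brauer, S. Chowla, *A note on the class-numbers of algebraic number fields*, Amer. J. Math. 78 (1956).
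* [BLMT] M. Belolipetsky, M. Lalín, P. Murillo, L. Thompson, *Counting Salem numbers of arithmetic hyperbolic 3-orbifolds*, Bull. Braz. Math. Soc. 53 (2022).
* [BP] A. Borel, G. Prasad, *Finiteness theorems for discrete subgroups of bounded covolume in semi-simple groups*, Publ. Math. IHÉS 69 (1989).
* [CGH] R. Cluckers, I. Glazer, Y. Hendel, *A number theoretic characterization of E-smooth and (FRS) morphisms: estimates on the number of $\mathbb Z/p^k\mathbb Z$-points*, Algebra Number Theory 17 (2023); arXiv:2103.00282.
* [CLZ] P. Cho, R. Lemke Oliver, A. Zaman, *Effective Brauer–Siegel theorems for Artin L-functions*, arXiv:2510.02309.
* [CMRT] M. Chu, P. Murillo, O. Romero, L. Thompson, *Counting Salem numbers arising from arithmetic hyperbolic orbifolds*, arXiv:2508.08003.
* [FLN] E. Frenkel, R. Langlands, B. C. Ngô, *Formule des traces et fonctorialité: le début d'un programme*, Ann. Sci. Math. Québec 34 (2010).
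* [GG] F. Götze, A. Gusakova, *On the distribution of Salem numbers*, J. Number Theory 216 (2020).
* [Gr] A. Grebennikov, *Multiplicities in the length spectrum and growth rate of Salem numbers*, arXiv:2309.02568.
* [GW] R. Gangolli, G. Warner, *Zeta functions of Selberg's type for some noncompact quotients of symmetric spaces of rank one*, Nagoya Math. J. 78 (1980); for compact quotients, R. Gangolli, J. Differential Geom. 12 (1977).
* [He] W. Hesselink, *Cohomology and the resolution of the nilpotent variety*, Math. Ann. 223 (1976).
* [HM] R. Howe, C. Moore, *Asymptotic properties of unitary representations*, J. Funct. Anal. 32 (1979).
* [Ma] G. Margulis, *Discrete Subgroups of Semisimple Lie Groups*, Springer, 1991.
* [Mk] J. Marklof, *On multiplicities in length spectra of arithmetic hyperbolic three-orbifolds*, Nonlinearity 9 (1996).
* [Oh] H. Oh, *Counting totally real units and eigenvalue patterns in $\mathrm{SL}_n(\mathbb Z)$ and $\mathrm{Sp}_{2n}(\mathbb Z)$ in thin tubes*, arXiv:2505.13288.
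* [On] T. Ono, *On the Tamagawa number of algebraic tori*, Ann. of Math. 78 (1963).
* [Pe] M. Peter, *The correlation between multiplicities of closed geodesics on the modular surface*, Comm. Math. Phys. 225 (2002).
* [PR] V. Platonov, A. Rapinchuk, *Algebraic Groups and Number Theory*, Academic Press, 1994.
* [Sk] H. Stark, *Some effective cases of the Brauer–Siegel theorem*, Invent. Math. 23 (1974).
* [St1] R. Steinberg, *Regular elements of semisimple algebraic groups*, Publ. Math. IHÉS 25 (1965).
* [St2] R. Steinberg, *Endomorphisms of linear algebraic groups*, Mem. Amer. Math. Soc. 80 (1968).
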